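\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathcal A}
\newcommand{\M}{\mathcal M}
\newcommand{\PP}{\mathcal P}
\newcommand{\Sc}{\mathcal S}
\newcommand{\va}{\mathbf a}
\newcommand{\vb}{\mathbf b}
\newcommand{\vD}{\mathbf D}
\newcommand{\ind}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Frob}{Frob}

\begin{document}

\title{Counting diagonal cubic surfaces with a Brauer--Manin obstruction}
\author{Claude}
\date{Autonomous unpublished manuscript}

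\begin{abstract}
We show that the number of diagonal cubic surfaces with integer coefficients of size at most $T$ and a Brauer--Manin obstruction to the Hasse principle is asymptotic to $cT^2(\log T)^{-2/3}$. The proof describes the obstruction by Hilbert symbols and one triple cubic symbol, and then estimates the resulting bilinear and trilinear character sums.
\end{abstract}

\maketitle

\section{Introduction}

This paper determines how often the Brauer group prevents a diagonal cubic surface from having a rational point. We begin with the history of these surfaces as counterexamples to the Hasse principle. After that come the main result, a plan of the proof, and a comparison with earlier work.

\subsection{From the Hasse principle to a counting problem}
For $\va=(a_0,a_1,a_2,a_3)$ with nonzero entries, let $X_\va\subset\mathbb P^3$ be the surface
\[
a_0x_0^3+a_1x_1^3+a_2x_2^3+a_3x_3^3=0 .
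\]
Cassels and Guy \cite{CG} found that for $\va=(5,12,9,10)$ it has points over every completion of $\Q$, but none over $\Q$. We say that $X_\va$ is \emph{obstructed} if it has adelic points but none orthogonal to $\Br X_\va$. Obstructed surfaces fail the Hasse principle, and Colliot-Th\'el\`ene and Sansuc conjectured that there are no other failures.

Colliot-Th\'el\`ene, Kanevsky and Sansuc \cite{CKS} showed how to compute the obstruction for a given $\va$. They gave infinitely many obstructed surfaces, and a criterion which shows that such surfaces have density zero. By contrast, a positive proportion of the $X_\va$ have adelic points \cite{BBL}. The problem that remains is to count the obstructed ones.

\subsection{Main result}
Define
\[
N(T):=\#\{\va\in(\Z\smallsetminus\{0\})^4:\ |a_i|\le T,\ X_\va\text{ is obstructed}\}.
\]
Put $f(p)=1/9$ for primes $p\equiv1\pmod 3$, and $f(p)=1$ for primes $p\equiv2\pmod3$.

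\begin{thm}\label{thm:main}
We have
\[
N(T)=\frac{cT^2}{(\log T)^{2/3}}\Bigl(1+O\bigl((\log T)^{-1/2000}\bigr)\Bigr),
\qquad
c=\frac{256\,\Gamma(1/9)^3}{3\,\Gamma(1/3)\Gamma(5/9)^6}\prod_p\Bigl(1-\frac1p\Bigr)^{10/3}\sigma_p>0 .
\]
The product runs over the primes in increasing order. For $p\ne3$,
\begin{equation}\label{eq:sigma}
\sigma_p=\frac{1+p^{-2}+p^{-4}+6f(p)\,p^{-1}(1+p^{-1/2}+p^{-1})^2}{(1-p^{-3/2})^4},
\end{equation}
and $\sigma_3>0$ is the local density defined in \eqref{eq:density}.
\end{thm}

The number $\sigma_3$ is determined by finitely many surfaces over $\Q_3$. We do not evaluate it in closed form.

\begin{cor}
At least $(c+o(1))T^2(\log T)^{-2/3}$ of the surfaces with $0<|a_i|\le T$ fail the Hasse principle. Under the conjecture of Colliot-Th\'el\`ene and Sansuc, this is the asymptotic number of failures.
\end{cor}

\subsection{Outline of the paper}
Section \ref{sec:param} parameterizes the surfaces that could be obstructed by six squarefree variables. Section \ref{sec:local} writes down a generator of the Brauer group and finds the local conditions, called admissibility, that an obstructed surface must satisfy. An admissible surface has an invariant in $\F_3$, and it is obstructed exactly when that invariant is nonzero. In Section \ref{sec:char} we express the invariant as a trilinear symbol plus local terms. Section \ref{sec:linked} removes the cubic characters from the count of admissible surfaces, and Section \ref{sec:average} shows that the invariant is equidistributed. The main term is evaluated in Section \ref{sec:asymptotic}. Four analytic lemmas are postponed to Section \ref{sec:lemmas}.

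\subsection{Remarks on the literature}
The criterion of \cite{CKS} leads to the bound $N(T)\le T^2(\log T)^{2+o(1)}$. We know of no sharper upper bound in the literature, and of no lower bound with the correct power of $T$. Bright \cite{Bright} extended the density zero statement to general families. Browning and Zanoli \cite{BZ} have recently proved the Hasse principle for almost all cubic surfaces, a result that does not bear on the diagonal family. Integral points on affine diagonal cubic surfaces are studied in \cite{LMU}.

Brauer--Manin obstructions have been counted in a family of quartic del Pezzo surfaces \cite{JS}, and for diagonal K3 and del Pezzo surfaces of degree two \cite{GLN,Shaw}. The work closest to ours is the asymptotic formula of Santens \cite{Santens} for diagonal quartic surfaces. We follow his overall plan: count the surfaces on which the local invariants are constant, and show that a fixed proportion of them are obstructed. Like him, we use Heath-Brown's idea of linked variables \cite{HB} for the first step.

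The second step is different. Uematsu \cite{Uematsu} proved that the Brauer groups of the $X_\va$ have no uniform generator. Santens meets the same difficulty and overcomes it by multiplying the coefficients by squares, which has no analogue for the prime exponent $3$. We use instead a generator that is uniform up to the choice of a cochain bounding a triple cup product. The resulting symbol is a relative of R\'edei's symbol and of the triple cubic residue symbol of \cite{AMM}. Its definition as a sum of differences between global and local cochains is that of arithmetic Chern--Simons theory \cite{CKKPY}. To estimate it we apply the Cauchy--Schwarz inequality twice, as in the trilinear large sieve of Koymans and Smith \cite{KS}, which was also used in \cite{CKR}.

\section{Parameterizing the surfaces}\label{sec:param}

Throughout, $T$ is large, $L=\log T$, $\zeta=e^{2\pi i/3}$ and $k=\Q(\zeta)$. Primes $p\equiv1\pmod3$ are called \emph{split} and primes $p\equiv 2\pmod 3$ \emph{inert}. We write $\tau(n)$ and $\omega(n)$ for the numbers of divisors and of prime divisors of $n$. Put $\|\va\|=a_0a_1a_2a_3$ and
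\[
\lambda_1=\frac{a_0a_1}{a_2a_3},\qquad \lambda_2=\frac{a_0a_2}{a_1a_3},\qquad \lambda_3=\frac{a_0a_3}{a_1a_2}.
\]
The six numbers $\lambda_i\lambda_j^{\pm1}$ with $i<j$ are the squares of the six ratios $a_m/a_n$ with $m<n$. So the $\lambda_i$ determine $\va$ up to cubes and a common factor. We call $\va\in(\Q^\times)^4$ \emph{generic} if the $\lambda_i$ are independent in $\Q^\times/\Q^{\times3}$.

A prime $p$ has \emph{type $j$} if exactly $j$ of the $\lambda_i$ have $p$-adic valuation prime to $3$. Up to permutation and addition of a constant, the valuations of $\va$ modulo $3$ are
\[
(0,0,0,0),\qquad(e,e,0,0),\qquad(e,-e,0,0),\qquad(e,0,0,0)\qquad(e\ne0)
\]
in types $0,1,2,3$ respectively. We use the following known results.

\begin{thm}\label{thm:CKS}
{\rm(a)} {\rm\cite[Proposition 1]{CKS}} If some $\lambda_i$ is a cube in a field $K\supset k$, then $H^1(K,\Pic\overline X_\va)=0$. If $\va$ is generic, then $H^1(K,\Pic\overline X_\va)\cong\Z/3$ for $K=\Q$ and $K=k$.

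{\rm(b)} {\rm\cite[Corollary to Proposition 2]{CKS}} If the $a_i$ are cubefree integers and some prime divides exactly one of them, then $X_\va$ is not obstructed.

{\rm(c)} {\rm\cite{Selmer}} If some $\lambda_i$ is a cube in $\Q$, then $X_\va$ satisfies the Hasse principle.
\end{thm}

Signs do not affect $X_\va$, so we count positive vectors. By (b), the obstructed ones lie in the set $\Sc$ of $\va\in[1,T]^4$ with no prime $p\neq3$ of type $3$. Separate the primes $p\ne3$ at which the valuation vector is a permutation of $(1,1,0,0)$. This writes each $\va\in\Sc$ uniquely as
\begin{equation}\label{eq:param}
\begin{aligned}
a_0&=b_0D_{11}D_{21}D_{31},& a_1&=b_1D_{11}D_{22}D_{32},\\
a_2&=b_2D_{12}D_{21}D_{32},& a_3&=b_3D_{12}D_{22}D_{31},
\end{aligned}
\end{equation}
where the $D_{ij}$ are squarefree, pairwise coprime and prime to $3\|\vb\|$. The remaining valuation vectors at primes $p\neq3$ are zero or have sum at least $3$. Hence $\|\vb\|$ is a power of $3$ times a cube-full number, and the sum over all $\vb$ that can occur satisfies
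\begin{equation}\label{eq:bsum}
\sum_\vb\|\vb\|^{-\theta}<\infty\qquad(\theta>1/3).
\end{equation}
We also have
\begin{equation}\label{eq:lambda}
\lambda_i(\va)=\lambda_i(\vb)(D_{i1}/D_{i2})^2,\qquad \prod_{i,j}D_{ij}\le T^2\|\vb\|^{-1/2}.
\end{equation}

\begin{lem}\label{lem:tails}
There are $O(T^2L^{-2})$ vectors $\va\in\Sc$ that have $\|\vb\|>L^{50}$, or that are obstructed and not generic.
\end{lem}

\begin{proof}
Each $\vb$ accounts for $O(T^2L^5\|\vb\|^{-1/2})$ vectors, by \eqref{eq:lambda}. So \eqref{eq:bsum} with $\theta=5/14$ gives the first claim.

Now let $\va$ be obstructed, and take a relation among the $\lambda_i$ modulo cubes. It cannot involve just one of them, by Theorem \ref{thm:CKS}(c). It cannot involve just two, since then some $a_m/a_n$ is a cube and there is a rational point. So it involves all three, and \eqref{eq:lambda} forces every $D_{ij}=1$. There are at most $L^{200}$ such vectors with $\|\vb\|\le L^{50}$.
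\end{proof}

\section{Local conditions for an obstruction}\label{sec:local}

\subsection{A generator of the Brauer group}
We identify $\F_3$ with $\mu_3$ by means of $\zeta$, and with $\frac13\Z/\Z$. For a field $K\supset k$, an element of $K^\times$ also denotes its Kummer character $G_K\to\F_3$. Cochains are written additively. For Brauer groups we refer to \cite{CTS}.

Let $\Pi=\F_3^2$ act on the free abelian group with basis $l_j,m_j$ $(j\in\F_3)$, the first coordinate shifting the index of $l_j$ and the second that of $m_j$. Let $M_0$ be the submodule of elements with coefficient sum zero. Put $N_l=\sum l_j$, $N_m=\sum m_j$ and $\nu=N_l-N_m$. Let $\tilde u,\tilde v:\Pi\to\{0,1,2\}$ lift the two coordinates, and regard them as integral $1$-cochains. Modulo $3$ we have
\[
d\tilde u\equiv d\tilde v\equiv0,\qquad d(l_2-l_0)\equiv-N_l\tilde u,\qquad d(m_2-m_0)\equiv-N_m\tilde v .
\]
It follows that
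\begin{equation}\label{eq:F}
F:=\tfrac13\Bigl(d\bigl((l_2-l_0)\cup\tilde v+\tilde u\cup(m_2-m_0)\bigr)+\nu\,\tilde u\cup\tilde v\Bigr)
\end{equation}
is a $2$-cochain with values in $M_0$, and that $dF=\nu\cdot\frac13d(\tilde u\cup\tilde v)$.

Now take $\va\in(K^\times)^4$, and write $X=X_\va$. Put
\[
u=a_1/a_0,\qquad v=a_3/a_2,\qquad s=-a_2/a_0,
\]
and choose cube roots $\alpha,\beta,\gamma$ of $u,v,s$. Let $U\subset X$ be the open set $a_0x_0^3+a_1x_1^3\ne0$. The assignment
\[
l_j\mapsto x_0+\zeta^j\alpha x_1,\qquad m_j\mapsto x_2+\zeta^j\beta x_3
\]
defines a map $M_0\to\overline K[U]^\times$. It is equivariant for $(u,v):G_K\to\Pi$, and it sends $\nu$ to $s$. Pull $F$ back to $G_K$ and set
\[
\Theta:=F-\gamma\cdot(\tilde u\cup\tilde v)\in C^2(G_K,\overline K[U]^\times),
\]
where the last term is $(g,g')\mapsto\gamma^{\tilde u(g)\tilde v(g')}$. Its coboundary is $s\cup u\cup v+s\cdot\frac13d(\tilde u\cup\tilde v)$, so
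\[
d\Theta=-s\cup u\cup v .
\]
Suppose that $K$ is $k$ or a finite completion of $k$. Then $H^3(K,\F_3)=0$, so there is a $B\in C^2(G_K,\F_3)$ with $dB=s\cup u\cup v$. We define $\A\in\Br U$ to be the class of the cocycle $\Theta+B$.

\begin{lem}\label{lem:class}
{\rm(i)} The class $\A$ lies in $\Br X$, and $3\A=0$.

{\rm(ii)} Suppose that $v$ is a cube in $K$, and let $\iota$ be the automorphism $x_3\mapsto\zeta x_3$. Then $\iota^*\A-\A$ is the constant cyclic algebra $(u,s)$.

{\rm(iii)} If $K=k$ and $\va\in(\Q^\times)^4$ is generic, then $\A$ generates $\Br X_k/\Br k$.

{\rm(iv)} Changing $\alpha$ or $\beta$ composes $\Theta$ with a $K$-automorphism of $U$. Changing $\gamma$ adds a multiple of $u\cup v$ to $\Theta$. The substitution $a_i\mapsto ta_it_i^3$, $x_i\mapsto x_i/t_i$ with $t,t_i\in K^\times$ leaves $\Theta$ unchanged, for suitable cube roots.
\end{lem}

\begin{proof}
(i) The divisors of $l_i$ and $m_j$ are supported on the nine lines $l_i=m_j=0$. These span a free $\Z[\Pi]$-module. The divisor of $F$ is a $2$-cocycle of $\Pi$ in this module, so it equals $dE$ for a $1$-cochain $E$. Thus $\A$ maps to zero in $H^2(K,\operatorname{Div}\overline X)$, and therefore lies in $\Br X$. By \eqref{eq:F}, $3\Theta$ is a coboundary.

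(ii) On $G_K$ we have $\tilde v=0$ and $d(m_2-m_0)=0$. So $\Theta=\frac13d\tilde u\cup(m_2-m_0)$, and $\A$ differs by a constant from the cyclic algebra $(u,m_2/m_0)$. As $\iota^*m_j=m_{j+1}$,
\[
\iota^*\A-\A=\Bigl(u,\frac{m_0^2}{m_1m_2}\Bigr)=(u,s)+\Bigl(u,\frac{m_0^3}{l_0l_1l_2}\Bigr).
\]
The last algebra is trivial, because its second entry is a norm from $K(\alpha)(X)$.

(iii) Cube roots of the $a_i$ identify $\overline X$ with the Fermat cubic, whose lines are defined over $k$. So $G_K$ acts on $\Pic\overline X$ through the Kummer map $\rho_\va:G_K\to V=\mu_3^4/\mu_3$. Up to sign, the image of $\A$ in $H^1(K,\Pic\overline X)$ is the class of $E$. It is therefore the pullback by $\rho_\va$ of a class $\theta\in H^1(V,\Pic\overline X)$ that does not depend on $K$ or $\va$. For $K=\Q_7$ and $\va=(1,2,7,7)$, part (ii) shows that $\A$ is not constant. Hence $\theta\ne0$. For generic $\va$ the map $\rho_\va$ is onto, so pullback is injective on $H^1$. Now apply Theorem \ref{thm:CKS}(a).

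(iv) The first two claims are immediate. For the third, use the cube roots $\alpha t_1/t_0$, $\beta t_3/t_2$ and $\gamma t_2/t_0$. Then $l_j$ is divided by $t_0$ and $m_j$ by $t_2$. By \eqref{eq:F}, the total degree of $F$ in the $l_j$ is $\tilde u\cup\tilde v$. So both terms of $\Theta$ change by $(t_2/t_0)\cdot(\tilde u\cup\tilde v)$.
\end{proof}

\subsection{Admissible surfaces}
The next lemma, an application of the chord construction, lets us work over $k$.

\begin{lem}\label{lem:chord}
{\rm(i)} If $\inv_w\A$ is not constant on $X(k_w)$, then it takes all three values.

{\rm(ii)} For generic $\va$, the surface $X$ is obstructed if and only if $X_k$ has adelic points but none orthogonal to $\A$.
\end{lem}

\begin{proof}
The zero-cycles cut on $X$ by lines not contained in $X$ are rationally equivalent. So a Brauer class takes the same value on all of them. Evaluation is locally constant, so local points may be moved into general position.

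(i) Let $h$ be the value on a line section. If $x$ and $y$ are values, possibly equal, then a chord shows that $h-x-y$ is a value. In particular the set of values is stable under $x\mapsto h-2x=x+h$. If it had exactly two elements $x,y$, then $h=0$, and $-x-y$ would be a third value.

(ii) By Theorem \ref{thm:CKS}(a), and since $[k:\Q]$ is prime to $3$, restriction $\Br X/\Br\Q\to\Br X_k/\Br k$ is an isomorphism of groups of order $3$. Let $\A'$ generate the source. An adelic point over $\Q$ is also one over $k$, and its pairing with $\A'$ is then doubled. Conversely, an adelic point over $k$ gives a zero-cycle of degree $2$ at each place of $\Q$. The residual points on the chords form an adelic point over $\Q$. Reciprocity for a rational line section shows that its pairing with $\A'$ is the negative of the original one.
\end{proof}

We say that $\va$ is \emph{admissible at $p\ne3$} if either
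\begin{itemize}
\item $p$ has type $0$, or
\item the $\lambda_i$ generate a cyclic subgroup of $\Q_p^\times/\Q_p^{\times3}$, and one of them is a cube in $\Q_p$.
\end{itemize}
We say that $\va$ is \emph{admissible at $3$} if, for the place $w\mid3$, the set $X(k_w)$ is nonempty and $\inv_w\A$ is constant on it. In both cases the condition depends only on the classes of the $\lambda_i$ in $\Q_p^\times/\Q_p^{\times3}$; for $p=3$ this follows from Lemma \ref{lem:class}(iv). We call $\va$ \emph{admissible} if it is admissible at every prime. The following lemma is close to \cite[Proposition 2]{CKS}, and we prove the form that we need.

\begin{lem}\label{lem:local}
{\rm(i)} If $\va$ is admissible at $p$ and $w\mid p$, then $X(k_w)\ne\emptyset$, the function $\inv_w\A$ is constant on $X(k_w)$, and $\inv_w(u\cup v)=0$.

{\rm(ii)} If $\va$ is generic and not admissible, then $X$ is not obstructed.
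\end{lem}

\begin{proof}
(i) At a place that is not split over $\Q$, the cubic Hilbert symbol of two rational numbers is fixed by the automorphism that inverts $\zeta$. It is therefore trivial, and this settles $p=3$.

Let $p\ne3$. Then $u$ and $v$ lie in a cyclic subgroup of $\Q_p^\times/\Q_p^{\times3}$, so their symbol vanishes. In type $0$ the surface has good reduction, and it has a local point by the Chevalley--Warning theorem and Hensel's lemma. The special fibre is geometrically simply connected, so the residue of $\A$ along it is constant, and hence so is $\inv_w\A$. In the other case some $\lambda_i\lambda_j^{\pm1}$ with $i\neq j$ is a cube, which gives a local point. Moreover $\Br X_{k_w}$ is constant, by Theorem \ref{thm:CKS}(a).

(ii) Suppose that $X$ has adelic points and that $\va$ is not admissible at $p$. If $p=3$, apply Lemma \ref{lem:chord}. If $p\neq3$ has type $3$, apply Theorem \ref{thm:CKS}(b). At an inert prime every unit is a cube, so types $1$ and $2$ are admissible. It remains to treat a split prime of type $1$ or $2$.

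Permute and scale so that the valuations are $(e,\pm e,0,0)$ modulo $3$. Comparing the valuations of $a_0x_0^3+a_1x_1^3$ and $a_2x_2^3+a_3x_3^3$ at a local point shows that $v$ is a cube in $\Q_p$, after exchanging the two pairs if necessary in type $1$. The element $s$ has valuation prime to $3$. The Hilbert symbol is a nondegenerate alternating form on the plane $\Q_p^\times/\Q_p^{\times3}$. So if $(u,s)$ were trivial at $p$, then $u$ would be a power of $s$ modulo cubes. All the $\lambda_i$ would then be powers of $s$, and the one with valuation divisible by $3$ would be a cube. This would make $\va$ admissible at $p$. Hence $(u,s)$ is nontrivial, and $\inv_w\A$ is not constant by Lemma \ref{lem:class}(ii). Now apply Lemma \ref{lem:chord}.
\end{proof}

For $\mathbf e\in\Z_{\ge0}^4$, let $\delta_p(\mathbf e)$ be the proportion of vectors in $\prod_ip^{e_i}\Z_p^\times$ that are admissible at $p$. Define
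\begin{equation}\label{eq:density}
\sigma_p:=\sum_{\mathbf e}\delta_p(\mathbf e)\,p^{-(e_0+e_1+e_2+e_3)/2}.
\end{equation}
For $p\ne3$, the proportion is $1,f(p),f(p),0$ in types $0,1,2,3$. With $t=p^{-1/2}$, the vectors in $\{0,1,2\}^4$ of types $0,1,2$ have generating functions
\[
1+t^4+t^8,\qquad 6(t^2+t^4+t^6),\qquad 12(t^3+t^4+t^5).
\]
This gives \eqref{eq:sigma}. If all $\lambda_i$ are cubes in $\Q_3$, then $X(\Q_3)\neq\emptyset$ and $\Theta=0$ over $k_w$. So $\sigma_3\ge\delta_3(\mathbf 0)\ge1/27$.

\section{A characteristic function for the obstruction}\label{sec:char}

For each finite place $w$ of $k$, fix an embedding $\overline k\to\overline{k}_w$ and a trilinear map
\[
B_w:(k_w^\times/k_w^{\times3})^3\to C^2(G_{k_w},\F_3)\qquad\text{with}\qquad dB_w(x,y,z)=x\cup y\cup z .
\]
Such a map is obtained by choosing its values on triples of basis vectors. Since $H^3(\widehat\Z,\F_3)=0$, we can arrange that $B_w(x,y,z)$ is inflated from the unramified quotient of $G_{k_w}$ whenever $x,y,z$ are unramified characters.

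For $x,y,z\in k^\times$, choose $B\in C^2(G_k,\F_3)$ with $dB=x\cup y\cup z$, and define
\[
[x,y,z]:=\sum_w\inv_w\bigl(B-B_w(x,y,z)\bigr)\in\F_3 .
\]
The term at $w$ vanishes if $x,y,z$ and $B$ are unramified at $w$, because $H^2(\widehat\Z,\F_3)=0$. So the sum is finite. By reciprocity it does not depend on $B$, and it is therefore trilinear.

\begin{prop}\label{prop:char}
Let $\va$ be generic and admissible. Then
\[
\ind_{X_\va\text{ obstructed}}=\frac{2-\zeta^{I(\va)}-\zeta^{-I(\va)}}3,
\qquad\text{where}\qquad
I(\va)=[s,u,v]+\sum_p\varphi_p(\va).
\]
Here $\varphi_p(\va)\in\F_3$ depends only on $p$ and on the classes of the $\lambda_i$ in $\Q_p^\times/\Q_p^{\times3}$. It vanishes if $p>7$ has type $0$.
\end{prop}

\begin{proof}
Choose points $P_w\in U(k_w)$, and put
\[
\varphi_p(\va)=\sum_{w\mid p}\inv_w\bigl(\Theta(P_w)+B_w(s,u,v)\bigr).
\]
By Lemmas \ref{lem:class}(iv) and \ref{lem:local}(i), this is independent of the $P_w$ and of the cube roots, and it depends only on the stated classes.

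Let $p>7$ have type $0$. We may assume that the $a_i$ are units. By the Hasse bound and Hensel's lemma, the equations $a_0x_0^3+a_1x_1^3=1$ and $a_2x_2^3+a_3x_3^3=-1$ have integral solutions in $k_w$. At the resulting point all $l_j$ and $m_j$ are units. Then $\Theta(P_w)+B_w(s,u,v)$ is an unramified cocycle with unit values, so its invariant is zero.

Finally, $I(\va)=\sum_w\inv_w\A(P_w)$, and this is the value of the pairing at every adelic point over $k$. Lemma \ref{lem:chord}(ii) completes the proof.
\end{proof}

\section{Character sums over linked variables}\label{sec:linked}

Put $\eps=1/20$, $\eta=1/320$ and $Z_0=\exp(L^\eps)$. Let $\PP_1,\PP_2,\PP_3$ be the sets of primes $p\equiv8\pmod9$ with $\log p$ in
\[
(L^\eta,L^{2\eta}],\qquad(L^{2\eta},L^{3\eta}],\qquad(L^{7\eta},L^{8\eta}]
\]
respectively. Then $\sum_{p\in\PP_i}1/p=(\eta/6)\log L+O(1)$.

Let $\M$ be the set of generic admissible $\va\in\Sc$ with $\|\vb\|\le L^{50}$. Let $\M^*\subset\M$ consist of those for which $D_{i1}$ has a prime factor in $\PP_i$ for each $i$. Extend $f$ to a multiplicative function supported on the squarefree integers prime to $3$. Let $\delta(\vb)$ be the product of the $\delta_p$ over $p\mid3\|\vb\|$, each evaluated at the valuation vector of $\vb$.

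\begin{prop}\label{prop:linked}
We have $\#(\M\smallsetminus\M^*)\ll T^2L^{-2/3-1/2000}$ and
\[
\#\M=\Sigma+O(T^2L^{-0.7}),\qquad\text{where}\qquad
\Sigma:=\sum_{\|\vb\|\le L^{50}}\delta(\vb)\sum_{\vD}\prod_{i,j}f(D_{ij}).
\]
The sum runs over the pairs $(\vb,\vD)$ that correspond to elements of $\Sc$.
\end{prop}

The indicator function of admissibility is
\begin{equation}\label{eq:W}
W=\prod_{p\mid3\|\vb\|}\ind_{\va\text{ admissible at }p}\ \cdot\ \prod_{i=1}^3\ \prod_{\substack{p\mid D_{i1}D_{i2}\\ p\text{ split}}}\ \prod_{j\ne i}\ind_{\lambda_j\in\Q_p^{\times3}} .
\end{equation}
Let $z_{ij}$ be the product of the inert primes dividing $D_{ij}$. These primes impose no condition in \eqref{eq:W}. So $z_{ij}$ is linked to the split primes in one direction only, and we can average over it when it is large. Put
\[
J(\vD)=\{i:\max(z_{i1},z_{i2})>Z_0\}.
\]
For $J\subset\{1,2,3\}$, define $W_J$ by replacing the factor at each prime $p$ in \eqref{eq:W} by its average when the $\lambda_j$ with $j\in J$ are multiplied by independent elements of $\Z_p^\times$.

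\begin{lem}\label{lem:replace}
Fix $J$ and $A>0$. In the sum of $W$ over the generic $\va\in\Sc$ with $\|\vb\|\le L^{50}$ and $J(\vD)=J$, we may replace $W$ by $W_J$ with an error $O_A(T^2L^{-A})$. The same holds if one $D_{i1}$ is also required to have no prime factor in $\PP_i$.
\end{lem}

\begin{proof}
There are at most $L^{200}$ vectors $\vb$, so we may fix one. By \eqref{eq:lambda}, genericity now means that the $\lambda_i$ with $i\notin J$ are independent modulo cubes. For each $j\in J$, split the sum into the cases $z_{j1}>Z_0$ and $z_{j1}\le Z_0<z_{j2}$, and let $z_j$ be the variable that is required to exceed $Z_0$. We average over the $z_j$ one at a time.

Fix everything except $z=z_j$, and let $N=\|\vb\|z^{-1}\prod D_{mn}$. Then $z$ runs over the squarefree products of inert primes that are prime to $N$ and lie in an interval $(Z_0,Z]$, where $Z\le T^2L^{50}/N$. It may also have to avoid the primes of $\PP_j$. It enters $\lambda_j$ through the factor $z^{\pm2}$, and it does not enter the other two $\lambda_i$.

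Let $Q$ be $9$ times the product of the split primes dividing $N$. The weight is a function of the class of $z$ in $(\Z/Q)^\times$ modulo cubes. Expand it in characters of this group; the coefficients have modulus at most $1$. By the Chinese remainder theorem, the trivial character gives the required average.

Every other character comes from a primitive cubic character of conductor $q\mid9N$. Write $9N=qn$, and note that $(z,N)=1$ is equivalent to $(z,n)=1$. Each $N$ arises from at most $6^{\omega(N)}\le\tau(q)^3\tau(n)^3$ choices of the fixed variables. We apply Lemma \ref{lem:mean} with $Y=9T^2L^{50}/n$. For any $A'$, the error is
\[
\ll T^2L^{50-A'}\sum_{n\le T^3}\frac{\tau(n)^4}{n}\ll T^2L^{66-A'} .\qedhere
\]
\end{proof}

Next we need upper bounds. Fix a vector $\vb$ of positive integers with $\|\vb\|\le L^{O(1)}$, and let $\mathcal R(\vb)$ be the region in which the four products in \eqref{eq:param} are at most $T$. Cover it by boxes $X_{ij}\le D_{ij}<2X_{ij}$, where the $X_{ij}$ are powers of $2$. Call a box \emph{essential} if it meets $\mathcal R(\vb)$ and $\prod X_{ij}\ge T^2\|\vb\|^{-1/2}L^{-10}$. Put
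\[
L_i=\log X_{i1}+\log L .
\]
In an essential box, each of the four constraints is sharp up to a factor $L^{O(1)}$. It follows that
\begin{equation}\label{eq:essential}
\log X_{i2}=\log X_{i1}+O(\log L),\qquad \sum_i\log X_{i1}=L+O(\log L).
\end{equation}

\begin{lem}\label{lem:boxes}
Suppose that a function of $\vD$ with values in $[0,1]$ has sum at most
\[
\Phi L^{o(1)}(L_1L_2L_3)^{-1}\prod X_{ij}
\]
over each essential box, where $\Phi\ge1$. Then its sum over $\mathcal R(\vb)$ is $\ll T^2\|\vb\|^{-1/2}\,\Phi L^{-1+o(1)}$.
\end{lem}

\begin{proof}
The $O(L^6)$ other boxes contribute $O(T^2\|\vb\|^{-1/2}L^{-4})$. In an essential box, the largest $L_i$ is $\gg L$. By \eqref{eq:essential}, the two smaller $X_{i1}$ determine the box up to $O((\log L)^4)$ choices. Summing $1/L_i$ over the values of either of them gives $O(\log L)$.
\end{proof}

Inside a box we use the standard estimate \cite[Chapter III.3]{Ten}
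\[
\sum_{n\le X}g(n)\ll\frac X{\log 2X}\exp\Bigl(\sum_{p\le X}\frac{g(p)}p\Bigr),
\]
valid for multiplicative $g$ with $0\le g\le1$. If $D_{i1}$ and $D_{i2}$ both carry the weight $g_i$, their sum is at most $L^{o(1)}X_{i1}X_{i2}\Phi_i/L_i$, where
\[
\Phi_i=L_i^{-1}\exp\Bigl(2\sum_{p\le2\max(X_{i1},X_{i2})}\frac{g_i(p)}p\Bigr).
\]
So in Lemma \ref{lem:boxes} we may take for $\Phi$ any upper bound for $\Phi_1\Phi_2\Phi_3$.

\begin{proof}[Proof of Proposition \ref{prop:linked}]
Apply Lemma \ref{lem:replace} for each $J$, and suppose first that $J\neq\{1,2,3\}$. On the vectors with $J(\vD)=J$ we have $W_J\le\prod_ig_i(D_{i1})g_i(D_{i2})$, for the following weights.
\begin{itemize}
\item For $i\notin J$, take $g_i(p)=3^{-|J|}$ at split primes and $g_i(p)=\ind_{p\le Z_0}$ at inert primes.
\item For $i\in J$, take $g_i(p)=3^{1-|J|}\prod_{j\notin J}\ind_{\lambda_j\in\Q_p^{\times3}}$ at split primes and $g_i(p)=1$ at inert primes.
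\end{itemize}
We sum first over the variables with $i\in J$. The $\lambda_j$ with $j\notin J$ are then fixed and independent, so Lemma \ref{lem:onesided} applies to the group that they generate. In the notation of that lemma, $\log q(\lambda_j)\ll L_j$. Up to symmetry and constant factors, we obtain these bounds:
\[
\renewcommand{\arraystretch}{1.4}
\begin{array}{l|ccc|c}
J&\Phi_1&\Phi_2&\Phi_3&\Phi\\ \hline
\{1,2\}&L_1^{1/9}L_3^{2/9}&L_2^{1/9}L_3^{2/9}&L^\eps L_3^{-8/9}&L^{2/9+\eps}\\
\{1\},\ L_2\ge L_3&L_1^{1/9}L_2^{2/3}L_3^{2/9}&L^\eps L_2^{-2/3}&L^\eps L_3^{-2/3}&L^{1/9+2\eps}\\
\emptyset&L^\eps&L^\eps&L^\eps&L^{3\eps}
\end{array}
\]
By Lemma \ref{lem:boxes} and \eqref{eq:bsum}, these sets $J$ contribute $\ll T^2L^{-7/9+\eps+o(1)}\ll T^2L^{-0.7}$.

For $J=\{1,2,3\}$, genericity is automatic and $W_J=\delta(\vb)\prod f(D_{ij})$. The weight $f$ gives $\Phi_i\ll L_i^{1/9}$. It gives $\Phi_i\ll L^\eps L_i^{-8/9}$ if $z_{i1},z_{i2}\le Z_0$. So we may drop the condition $J(\vD)=\{1,2,3\}$ at a cost of $O(T^2L^{-0.7})$. This proves the formula for $\#\M$.

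Finally, suppose that $J(\vD)=\{1,2,3\}$ and that $D_{i1}$ has no prime factor in $\PP_i$. In an essential box we then have $\log X_{i1}\gg L^\eps$, so all of $\PP_i$ lies below $X_{i1}$. The sum over $D_{i1}$ is thus reduced by a factor $L^{-\eta/6}$, and we may take $\Phi=L^{1/3-\eta/6}$. As $\eta/6=1/1920$, this gives the bound for $\M\smallsetminus\M^*$.
\end{proof}

\section{Averaging the invariant}\label{sec:average}

\begin{prop}\label{prop:equi}
There is a constant $c_0>0$ such that
\[
\sum_{\va\in\M^*}\zeta^{I(\va)}\ll T^2\exp(-c_0L^\eta).
\]
\end{prop}

\begin{proof}
For $\va\in\M^*$, let $p,q,r$ be the least primes of $\PP_1,\PP_2,\PP_3$ that divide $D_{11},D_{21},D_{31}$ respectively. Write
\[
\va=(a_0'pqr,\ a_1'p,\ a_2'q,\ a_3'r),
\]
and fix $\va'\in\Sc$. The resulting vectors $\va$ are automatically generic. Apart from admissibility, the constraints on $(p,q,r)$ are $pqr\le T/a_0'$ and conditions on each prime separately.

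Partition the triples according to the classes of $p,q,r$ in $\Z_\ell^\times/\Z_\ell^{\times3}$ for all primes $\ell\mid210\|\va'\|$. This gives $O(27^{\omega(\|\va'\|)})$ product sets. On each of them, admissibility at these $\ell$ and the values $\varphi_\ell$ are constant. The primes $p,q,r$ are inert and of type $1$, so $\va$ is admissible at them. Each of the three is a cube at the other two, so $\varphi_p$ depends only on $p$, and likewise for $q$ and $r$. All remaining $\varphi_\ell$ vanish.

In the obvious notation,
\[
s=s'p^{-1}r^{-1},\qquad u=u'q^{-1}r^{-1},\qquad v=v'q^{-1}r .
\]
Expand $[s,u,v]$ by trilinearity. Only two terms involve all three primes. So on each product set of admissible triples,
\[
I(\va)=[p,q,r]-[p,r,q]+F_1(p,q)+F_2(p,r)+F_3(q,r)
\]
for some functions $F_i$.

Split the ranges of $p,q,r$ dyadically and apply Lemma \ref{lem:trilinear}. Each nonempty dyadic box has $PQR\le T^2\|\va'\|^{-1/2}$, and there are $O(L)$ boxes. The proposition follows, since \eqref{eq:param} and \eqref{eq:bsum} give
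\[
\sum_{\va'\in\Sc}27^{\omega(\|\va'\|)}\|\va'\|^{-1/2}\ll L^{O(1)} .\qedhere
\]
\end{proof}

\section{Asymptotic evaluation of $N(T)$}\label{sec:asymptotic}

We first evaluate the sum $S(\vb)$ of $\prod f(D_{ij})$ over all integer points of $\mathcal R(\vb)$, with no coprimality conditions. For $p\neq3$ we have $f(p)=\frac59-\frac49\bigl(\frac p3\bigr)$. The Selberg--Delange method \cite[Chapter II.5]{Ten} therefore gives
\begin{equation}\label{eq:SD}
\sum_{n\le x}f(n)=\frac{Cx}{(\log x)^{4/9}}\Bigl(1+O\Bigl(\frac1{\log x}\Bigr)\Bigr),\qquad
C=\frac1{\Gamma(5/9)}\prod_p\Bigl(1-\frac1p\Bigr)^{5/9}\Bigl(1+\frac{f(p)}p\Bigr).
\end{equation}

\begin{lem}\label{lem:volume}
For vectors $\vb$ of positive integers with $\|\vb\|\le L^{O(1)}$, we have
\[
S(\vb)=\frac{8C^6\,\Gamma(1/9)^3}{\Gamma(1/3)}\cdot\frac{T^2}{\|\vb\|^{1/2}L^{2/3}}\bigl(1+O(L^{-1/40})\bigr).
\]
\end{lem}

\begin{proof}
The terms with some $D_{ij}\le Z_0$ are negligible, by Lemma \ref{lem:boxes} with $\Phi=L^{2/9+\eps/9}$. Divide the remaining range of each variable into intervals of ratio $1+\Delta$, where $\Delta=L^{-1/40}$. By \eqref{eq:SD}, the sum of $f$ over such an interval is $1+O(\Delta)$ times the integral of $C(\log y)^{-4/9}$. So, up to a factor $1+O(\Delta)$, the sum lies between the values of
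\[
C^6\int\prod_{i,j}e^{t_{ij}}\,t_{ij}^{-4/9}\,dt_{ij}\qquad\bigl(t_{ij}>L^\eps,\ (e^{t_{ij}})\in\mathcal R(\vb)\bigr)
\]
obtained on replacing $T$ by $T(1+\Delta)^{\pm3}$.

Let $y_0,\dots,y_3\ge0$ be the differences between the two sides of the four logarithmic constraints. In the coordinates $y_0,\dots,y_3,t_{21},t_{31}$, the Jacobian factor is $1/2$, and
\[
\prod e^{t_{ij}}=T^2\|\vb\|^{-1/2}e^{-(y_0+y_1+y_2+y_3)/2}.
\]
The range $\sum y_m>20\log L$ is negligible. Outside it, $t_{i2}=t_{i1}+O(\log L)$ and $\sum t_{i1}=L+O(\log L)$. The integral over the $y_m$ gives $16$. Up to a factor $1+O(\Delta)$, the remaining integral is
\[
\int_{\substack{t_1+t_2+t_3=L\\ t_i>0}}(t_1t_2t_3)^{-8/9}\,dt_2\,dt_3=\frac{\Gamma(1/9)^3}{\Gamma(1/3)}L^{-2/3}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For each $\vb$, the function $\prod f(D_{ij})$ restricted by the coprimality conditions is multiplicative in six variables. Write it as the convolution of the unrestricted function with a function $h_\vb$. The Euler factor of $h_\vb$ at $p$ is
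\[
\frac{1+\ind_{p\nmid\|\vb\|}\,f(p)\sum Y_{ij}}{\prod(1+f(p)Y_{ij})} .
\]
This has no linear terms when $p\nmid\|\vb\|$. So, writing $|\mathbf d|=\prod d_{ij}$, we have
\[
\sum_{\mathbf d}|h_\vb(\mathbf d)|\,|\mathbf d|^{-2/3}\ll\|\vb\|^{1/100}.
\]
The inner sum in $\Sigma$ equals $\sum_{\mathbf d}h_\vb(\mathbf d)S(\vb')$, where $\vb'$ is formed from $\vb$ and $\mathbf d$ as in \eqref{eq:param}. Here $\|\vb'\|^{1/2}=\|\vb\|^{1/2}|\mathbf d|$.

The bound $S(\vb')\ll T^2L^5\|\vb'\|^{-1/2}$ disposes of the terms with $|\mathbf d|>L^{30}$. We apply Lemma \ref{lem:volume} to the others, and complete the sums over $\mathbf d$ and $\vb$ using \eqref{eq:bsum}. By \eqref{eq:density},
\[
\sum_\vb\frac{\delta(\vb)}{\|\vb\|^{1/2}}\sum_{\mathbf d}\frac{h_\vb(\mathbf d)}{|\mathbf d|}=\prod_p\frac{\sigma_p}{(1+f(p)/p)^6}.
\]
This product converges absolutely and is positive. Hence
\[
\Sigma=\frac{8\,\Gamma(1/9)^3}{\Gamma(1/3)\Gamma(5/9)^6}\prod_p\Bigl(1-\frac1p\Bigr)^{10/3}\sigma_p\cdot\frac{T^2}{L^{2/3}}\bigl(1+O(L^{-1/40})\bigr).
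\]

By Lemmas \ref{lem:tails} and \ref{lem:local}, all but $O(T^2L^{-2})$ of the obstructed positive vectors lie in $\M$. By Propositions \ref{prop:char}, \ref{prop:linked} and \ref{prop:equi}, the number of obstructed vectors in $\M$ is $\frac23\Sigma+O(T^2L^{-2/3-1/2000})$. Multiplying by the $16$ choices of signs gives the theorem.
\end{proof}

\begin{rem}
The proof shows that, asymptotically, exactly two thirds of the generic admissible surfaces are obstructed. The exponent of the logarithm is $6\cdot\frac59-4$. It reflects six variables, an average local density $\frac59$ for each, and four height constraints.
\end{rem}

\section{Lemmas on character sums}\label{sec:lemmas}

The first lemma is a bilinear estimate of a standard kind.

\begin{lem}\label{lem:bilinear}
Let $Q,Z\ge2$, and let $|c_z|\le1$ be supported on squarefree $z\le Z$ prime to $3$. Let $\chi$ run over the primitive cubic Dirichlet characters of conductor at most $Q$ and prime to $3$. Then
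\[
\sum_\chi\Bigl|\sum_zc_z\chi(z)\Bigr|\ll QZ\bigl(Z^{-1/2}+Q^{-1/24}(\log Z)^6\bigr).
\]
\end{lem}

\begin{proof}
Each $\chi$ is a cubic residue symbol $(\cdot/\xi)_3$, with $\xi\equiv1\pmod3$ in $\Z[\zeta]$ of norm at most $Q$. In particular there are $O(Q)$ characters.

Suppose that $Q\ge Z^6$. Apply the Cauchy--Schwarz inequality and extend the sum to all such $\xi$. For $z\ne z'$, cubic reciprocity shows that $(z/\xi)_3\overline{(z'/\xi)_3}$ is a nontrivial character of $\xi$ modulo $zz'$. Counting lattice points in residue classes bounds its sum by $O(Q^{1/2}Z^2+Z^4)$. So the sum of squares is $\ll QZ+Q^{1/2}Z^4+Z^6\ll QZ$, which gives the first term.

Suppose that $Q<Z^6$. The multiplicative large sieve \cite[Theorem 7.13]{IK}, applied to the twelfth power of the inner sum, gives
\[
\sum_\chi\Bigl|\sum_zc_z\chi(z)\Bigr|^{24}\ll(Q^2+Z^{12})Z^{12}(\log Z)^{143}\ll Z^{24}(\log Z)^{143}.
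\]
H\"older's inequality now gives the second term.
\end{proof}

\begin{lem}\label{lem:mean}
Let $n\ge1$ and $Y\le T^3$, and let $\PP$ be a set of primes not exceeding $\exp(L^{\eps/2})$. Let $\mathcal Z$ be the set of squarefree products of inert primes that neither divide $n$ nor lie in $\PP$. Then for every $A>0$,
\[
\sum_\chi\tau(q_\chi)^3\max_{Z\le Y/q_\chi}\Bigl|\sum_{\substack{z\in\mathcal Z\\ Z_0<z\le Z}}\chi(z)\Bigr|\ll_A\tau(n)\,YL^{-A},
\]
where $\chi$ runs over the nontrivial primitive cubic Dirichlet characters and $q_\chi$ is the conductor.
\end{lem}

\begin{proof}
Let $A_1$ be large in terms of $A$. Suppose first that $q_\chi\le L^{A_1}$, and let $Z\ge Z_0$. With $\chi_{-3}$ the quadratic character modulo $3$, we have
\[
\sum_{z\in\mathcal Z}\frac{\chi(z)}{z^s}=\Bigl(\frac{L(s,\chi)}{L(s,\chi\chi_{-3})}\Bigr)^{1/2}G(s)\prod_{\substack{p\text{ inert}\\ p\mid n\text{ or }p\in\PP}}\Bigl(1+\frac{\chi(p)}{p^s}\Bigr)^{-1},
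\]
where $G$ is holomorphic and bounded for $\Re s\ge3/4$. Both characters are complex, so there is no exceptional zero. Consider the region
\[
\Re s\ge1-c_1/\sqrt{\log Z},\qquad|\Im s|\le\exp(\sqrt{\log Z}),
\]
with $c_1>0$ small. There the first factor is holomorphic and $\ll L^{O(1)}$. The last product is $\ll\tau(n)L^{O(1)}$, because the primes of $\PP$ are at most $\exp(\sqrt{\log Z})$. Perron's formula bounds the sum over $z\le Z$ by $\tau(n)L^{O(1)}Z\exp(-c_2\sqrt{\log Z})$. This suffices for these conductors.

For the others, take dyadic ranges $Q<q_\chi\le2Q$ and $Z_1<z\le2Z_1$, where $Q\ge L^{A_1}$, $Z_1\ge Z_0$ and $QZ_1\le Y$. Absorb the component of $\chi$ modulo $9$ into the coefficients. Split the range of $z$ into about $L^{A_1/100}$ equal intervals. Any partial sum consists of complete intervals and a remainder of size $O(Z_1L^{-A_1/100})$. Apply Lemma \ref{lem:bilinear} to each interval. Without the weight $\tau(q_\chi)^3$, the sum of the maxima over $\chi$ is then $\ll QZ_1L^{-A_1/100}$.

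We have $\sum_\chi\tau(q_\chi)^6\ll QL^{127}$. So by the Cauchy--Schwarz inequality, the weighted sum is $\ll YL^{64-A_1/200}$. There are $O(L^2)$ pairs of ranges.
\end{proof}

The next bound is one-sided, but it holds with no restriction on the conductors.

\begin{lem}\label{lem:onesided}
Let $\Lambda\subset\Q^\times/\Q^{\times3}$ have order $3$ or $9$. For $\lambda\in\Lambda$, let $q(\lambda)$ be $3$ times the product of the primes at which $\lambda$ has valuation prime to $3$. Then for $X\ge3$,
\[
\sum_{\substack{p\le X\text{ split}\\ \Lambda\text{ trivial in }\Q_p^\times/\Q_p^{\times3}}}\frac1p\le\frac1{2|\Lambda|}\Bigl(\log\log X+\sum_{\lambda\ne1}\log\log q(\lambda)\Bigr)+O(1).
\]
\end{lem}

\begin{proof}
Let $\psi_\lambda$ be the primitive Hecke character of $k$ attached to $\sqrt[3]\lambda$. The quantity $|\Lambda|^{-1}\sum_\lambda\psi_\lambda(\mathfrak p)$ is nonnegative, and it equals $1$ at both primes $\mathfrak p$ above each $p$ in the sum. For $\lambda\ne1$,
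\[
\Re\sum_{N\mathfrak p\le X}\frac{\psi_\lambda(\mathfrak p)}{N\mathfrak p}=\log\Bigl|L\Bigl(1+\frac1{\log X},\psi_\lambda\Bigr)\Bigr|+O(1)\le\log\log q(\lambda)+O(1).
\]
The last step uses the standard bound $L(\sigma,\psi_\lambda)\ll\log q(\lambda)$ for $\sigma>1$. The trivial character contributes $\log\log X+O(1)$.
\end{proof}

Last, we prove the trilinear estimate.

\begin{lem}\label{lem:trilinear}
Let $p,q,r$ run over the primes of $\PP_1,\PP_2,\PP_3$ in $(P,2P]$, $(Q,2Q]$, $(R,2R]$ respectively. Let $c_1,c_2,c_3$ be functions of modulus at most $1$. There is an absolute constant $\kappa>0$ such that, uniformly in $Y$,
\[
\sum_{pqr\le Y}c_1(p,q)\,c_2(p,r)\,c_3(q,r)\,\zeta^{[p,q,r]-[p,r,q]}\ll PQR\exp(-\kappa L^\eta).
\]
\end{lem}

\begin{proof}
Call the sum $\Omega$. Apply the Cauchy--Schwarz inequality in $(q,r)$, which duplicates $p$, and then in $(p_1,p_2,r)$, which duplicates $q$. By trilinearity,
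\begin{equation}\label{eq:CS}
|\Omega|^4\le P^2Q^2R^3\sum_{p_1,p_2,q_1,q_2}\Bigl|\sum_r\zeta^{[x,y,r]-[x,r,y]}\Bigr|,\qquad x=\frac{p_1}{p_2},\quad y=\frac{q_1}{q_2}.
\end{equation}
Here $r$ runs over the primes $r\equiv8\pmod 9$ in a subinterval of $(R,2R]$. The terms with $p_1=p_2$ or $q_1=q_2$ are acceptable. So we assume that the four primes are distinct, and we let $\Xi$ be the set of places of $k$ dividing $3p_1p_2q_1q_2$.

\emph{The symbol as a Frobenius element.} No place of $\Xi$ is split over $\Q$, so $x\cup y$ vanishes at each of them. Let $G_\Xi$ be the Galois group of the maximal extension of $k$ unramified outside $\Xi$. Since $k$ has class number one, $H^2(G_\Xi,\mu_3)$ injects into $\bigoplus_{w\in\Xi}\Br k_w$. Hence $x\cup y=dh$ for a $1$-cochain $h$ of $G_\Xi$.

Let $e$ be the $1$-cochain $g\mapsto y(g)r(g)$, so that $de=-y\cup r-r\cup y$. Then
\[
d(h\cup r)=x\cup y\cup r,\qquad d(x\cup e-h\cup r)=x\cup r\cup y .
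\]
We compute the two symbols with these cochains. At a place of $\Xi$, the prime $r$ is a cube, so the global and local cochains all vanish. At a place outside $\Xi$ and prime to $r$, everything is unramified. At the place $r$, both $x$ and $y$ are cubes. There the cochains $B_w$ vanish, $h$ is an unramified character, and the two global cochains are $\pm h\cup r$. Therefore
\[
[x,y,r]-[x,r,y]=\pm2h(\Frob_r^2),
\]
where $\Frob_r$ is a Frobenius element over $\Q$ and the sign is fixed.

\emph{The class function has mean zero.} The triple $(x,y,-h)$ is a homomorphism from $G_k$ onto the Heisenberg group of order $27$. Let $H$ be the compositum of the corresponding field, its complex conjugate and $\Q(e^{2\pi i/9})$. Put $\Gamma=\Gal(H/\Q)$, $\Gamma_k=\Gal(H/k)$ and $E=k(\sqrt[3]x,\sqrt[3]y)$. Then $\Gamma_k$ is a $3$-group of bounded order. Its subgroup $\Gal(H/E)$ is central in $\Gamma_k$, and $h$ restricts to a homomorphism on it.

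Each $g\in\Gamma\smallsetminus\Gamma_k$ has order $2$ on $E$ and acts on $\Gal(E/k)$ by inversion. So $g^2$ lies in $\Gal(H/E)$. It commutes with $\Gamma_k$ and with $g$, and is thus central in $\Gamma$. Hence $\zeta^{\pm2h(g^2)}$ is a class function on the set $\mathcal C$ of elements that invert $e^{2\pi i/9}$.

Choose $g_1,g_2\in\Gamma_k$ whose images generate $\Gal(E/k)$, and let $z$ be their commutator. Then $h(z)\ne0$, and $z$ fixes $e^{2\pi i/9}$. Conjugation by $g\in\mathcal C$ sends $z$ to the commutator of $g_1^{-1}$ and $g_2^{-1}$, which is again $z$. Consequently
\[
h((gz)^2)=h(g^2)+2h(z).
\]
As $\mathcal Cz=\mathcal C$, the class function has mean zero on $\mathcal C$.

\emph{Applying Chebotarev's theorem.} The field $H$ has bounded degree and is ramified only at $3p_1p_2q_1q_2$. So its discriminant satisfies $\log|d_H|\ll L^{3\eta}$, whereas $\log R\gg L^{7\eta}$. We use the theorem of Lagarias and Odlyzko \cite[Theorem 1.3]{LO}. For fields of bounded degree, and for $\log R$ exceeding a constant multiple of $(\log|d_H|)^2$, it gives Chebotarev's theorem with error
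\[
O\bigl(R^{\beta_0}+R\exp(-\kappa_1\sqrt{\log R})\bigr),
\]
where $\beta_0$ is a possible simple real zero of the Dedekind zeta function of $H$. By Stark \cite[Theorem 3]{Stark}, such a zero belongs to a subfield of degree at most $2$. The only quadratic subfield of $H$ is $k$, so $\beta_0$ is bounded away from $1$.

The inner sum in \eqref{eq:CS} is therefore $\ll R\exp(-\kappa_1\sqrt{\log R})$. Altogether,
\[
|\Omega|^4\ll(PQR)^4\bigl(P^{-1}+Q^{-1}+\exp(-\kappa_1\sqrt{\log R})\bigr),
\]
and the lemma follows because $P,Q\gg\exp(L^\eta)$.
\end{proof}

\end{document}
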